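\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
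\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Det}{Det}
\font\wncyr=wncyr10
\newcommand{\sha}{\text{\wncyr X}}

\begin{document}

\title[ETNC for CM elliptic curves]{The equivariant Tamagawa number conjecture for CM elliptic curves in analytic rank at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be an elliptic curve with complex multiplication by $\cO_K$ whose torsion field is abelian over $K$. Suppose that each Hecke character of $K$ occurring in $L(E/F,s)$ either has non-zero central value, or is self-dual with a simple central zero. We prove the equivariant Tamagawa number conjecture for $E/F$, at every prime, with coefficients in the full endomorphism ring of $\Res_{F/K}E$. This order is usually not maximal, so the result gives congruences between central values and central derivatives as well as the Birch--Swinnerton-Dyer formula. When $E$ is defined over $\Q$ and $F/\Q$ is Galois, we prove the conjecture for the group ring $\Z[\Gal(F/\Q)]$, which need not be commutative.
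\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

Let $K$ be an imaginary quadratic field. A Hecke character $\lambda$ of $K$ attached to a CM abelian variety is \emph{self-dual} if $\lambda(\overline{\fa})=\overline{\lambda(\fa)}$ for all $\fa$. We consider characters satisfying
\begin{equation}\label{H}
\text{either $L(\lambda,1)\neq0$, or $\lambda$ is self-dual and $\ord_{s=1}L(\lambda,s)=1$.}\tag{H}
\end{equation}
If an order $\fA$ acts on an abelian variety $A$ over a number field, we write $\mathrm{ETNC}(A,\fA)$ for the equivariant Tamagawa number conjecture of Burns--Flach \cite[Conj.~4]{BF01} for the pair $(h^1(A)(1),\fA)$. It is recalled in \S\ref{subsec:ETNC}, where we also fix a sign convention. For $\fA=\Z$ it is the Birch--Swinnerton-Dyer conjecture.

\begin{thmintro}\label{thmA}
Let $E$ be an elliptic curve over a number field $F$ with $\End_F(E)\simeq\cO_K$ and $F(E_{\rm tors})/K$ abelian, and let $\psi_E$ be its Hecke character. Suppose that every Hecke character $\lambda$ of $K$ with $\lambda\circ N_{F/K}=\psi_E$ satisfies \eqref{H}. Then
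\[
\mathrm{ETNC}\bigl(\Res_{F/K}E,\ \End_K(\Res_{F/K}E)\bigr)
\]
holds. In particular, ${\rm rank}_\Z E(F)=\ord_{s=1}L(E/F,s)$, the group $\sha(E/F)$ is finite, and the full Birch--Swinnerton-Dyer formula holds for $E/F$.
\end{thmintro}

When $E$ is defined over $K$, the order in Theorem~\ref{thmA} is the group ring $\cO_K[\Gal(F/K)]$.

Castella \cite[Thm.~A]{Cas} proved the $p$-part of the Birch--Swinnerton-Dyer formula for $E/F$ when $L(\psi_E,s)$ has a simple zero and $p\nmid 6h_K$ is a prime of good reduction that splits in $K$, under a condition on the conductor at the primes ramified in $K$. This extended work of Rubin \cite{Rub91} over $\Q$. For $L(E/F,1)\neq0$, the full formula and its refinement over the maximal order are due to Burungale--Flach \cite{BuF}. Equivariant results over imaginary quadratic fields are obtained in \cite{BH} and \cite[\S10.2]{BB}, the latter including CM elliptic curves. The recent preprint \cite{OAI} gives the non-equivariant formula for elliptic curves over $\Q$ of analytic rank at most one.

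\begin{rem}\hfill
\begin{enumerate}
\item Self-duality is not listed among the hypotheses of \cite[Thm.~A]{Cas}, but it is a standing assumption in the proof (see \cite[\S5]{Cas}), and we read that theorem accordingly.
\item Any number of the characters $\lambda$ in Theorem~\ref{thmA} may vanish at $s=1$.
\item Over a maximal order, the conjecture determines each leading term up to a unit. Over a non-maximal order it also predicts congruences among these units, and these may link a central value with a central derivative. They do not follow from Birch--Swinnerton-Dyer formulae for the separate characters.
\end{enumerate}
\end{rem}

For curves over $\Q$ we can allow non-commutative coefficients.

\begin{thmintro}\label{thmB}
Let $E/\Q$ be an elliptic curve with complex multiplication by an order of $K$, and with Hecke character $\psi$. Let $F/\Q$ be a finite Galois extension with $FK/K$ abelian. Suppose that $\psi\chi$ satisfies \eqref{H} for every character $\chi$ of $\Gal(FK/K)$. Then $\mathrm{ETNC}(\Res_{F/\Q}E,\Z[\Gal(F/\Q)])$ holds.
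\end{thmintro}

For example, let $E$ be the curve $x^3+y^3=1$, and let $F=\Q(\sqrt{-3},\sqrt[3]{q})$ for a prime $q\equiv4,7\pmod 9$ modulo which $3$ is not a cube. Here $L(E,1)\ne0$, and the two non-trivial twists are the curves $x^3+y^3=q$ and $x^3+y^3=q^2$. These have analytic rank one by \cite{DV} and the Gross--Zagier formula \cite{YZZ}. So the whole conjecture holds for infinitely many $S_3$-extensions over which $E$ has rank $4$. We know of no earlier verification at all primes for a non-abelian group and a curve of positive rank.

Both theorems will be deduced from a result for abelian varieties over $K$.

\begin{thmintro}\label{thmC}
Let $\fA$ be any order in a finite product of number fields, acting on an abelian variety $A/K$ so that $\rH_1(A(\C),\Z)$ is an invertible $\fA$-module. If all the Hecke characters attached to $A$ satisfy \eqref{H}, then $\mathrm{ETNC}(A,\fA)$ holds.
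\end{thmintro}

\subsection{About the proofs}

As in Kato \cite{Kato} and Burungale--Flach \cite{BuF}, we work with the class $z_\gamma$ in the Galois cohomology of $T_pA$ obtained by twisting elliptic units. Two facts about it are needed.

The first is that $z_\gamma$ is a basis of the determinant of cohomology over $\fA\otimes\Z_p$. Johnson-Leung--Kings \cite{JLK} proved the two-variable Main Conjecture one character at a time. Following Burns--Greither \cite{BG}, they reduced the equivariant statement to the vanishing of a $\mu$-invariant, which Gillard \cite{Gil} had established for split $p>3$. In \S\ref{sec:IMC} we obtain this vanishing for every $p$, by the algebraic independence method of Sinnott \cite{Sin} and Gillard.

The second is the relation of $z_\gamma$ to the leading terms. Because we want congruences between different characters, an equality up to a unit, such as an index formula gives, is not enough. For central values the exact relation is Kato's explicit reciprocity law. For central derivatives it is Theorem~\ref{thm:PR}, a formula of the type conjectured by Perrin-Riou \cite{PR93}. Under assumptions on the reduction at $p$, formulae of this type are proved in \cite{Rub92,BDV,BKO}.

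To treat all $p$ alike, we differentiate along a cyclic extension of degree $p^k$ and prime conductor $\ell$, in which $p$ and all the bad primes split completely, and then let $k$ grow. The resulting derivative of $L$-values is computed twice in terms of the Mazur--Tate height \cite{MT}:
\begin{itemize}
\item from the zeta element, by a variant of Rubin's height formula \cite{Rub94} (Proposition~\ref{prop:rubin});
\item from a Heegner point, by a variant of Perrin-Riou's proof of the $p$-adic Gross--Zagier formula \cite{PR87} (Theorem~\ref{thm:GZ}).
\end{itemize}
The Chebotarev theorem lets us choose $\ell$ so that the height can be cancelled. Tame characters at varying primes, and a tame height formula, are also used in \cite{OAI}, there to compute valuations for elliptic curves over $\Q$. We use no result of that paper.

Theorem~\ref{thmB} requires a descent of reduced norms from $\cO_K\otimes\Z_p$ to $\Z_p$. This extension may be wildly ramified, so we carry out the descent by an explicit computation in \S\ref{subsec:descent}.

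\subsection{About the hypotheses}

No condition is imposed on $p$, on the conductor, or on the class number. The statement one would most like covers every CM elliptic curve of analytic rank at most one over every number field, and we fall short of it in two ways. We cannot treat a simple zero of a character that is not self-dual, for which no construction of a rational point is known. We also need $F(E_{\rm tors})/K$ to be abelian, since our zeta element comes from elliptic units. In particular, we do not treat general totally real base fields.

\section{Zeta elements}\label{sec:zeta}

We regard $K\subset\overline{\Q}\subset\C$. Fix a prime $p$, and identify $\C$ with $\C_p$ by an arbitrary isomorphism. Frobenius elements and reciprocity maps are arithmetic.

\subsection{CM abelian varieties}

Let $(A,\fA)$ be as in Theorem~\ref{thmC}, without assuming \eqref{H} for now. Put
\[
L=\fA\otimes\Q,\quad\fA_p=\fA\otimes\Z_p,\quad H_A=\rH_1(A(\C),\Z),\quad T=H_A\otimes\Z_p,\quad V=H_A\otimes\Q_p.
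\]
We let $\fA$ act on $A^\vee$ by dual endomorphisms. For a homomorphism $\sigma:L\to\C=\C_p$, a subscript $\sigma$ denotes extension of scalars along $\sigma$. The Frobenius at a good prime $v\nmid p$ acts on $V$ by an element $\lambda(v)\in L$. The Hecke characters attached to $A$ are the $\lambda_\sigma=\sigma\circ\lambda$.

The real vector space $\Lie(A^\vee)\otimes_\Q\R=\rH_1(A^\vee(\C),\R)$ is dual to $H_A\otimes\R$, once we divide the natural pairing by $2\pi i$. So each $\gamma\in H_A$ defines a linear form on it, which we extend to
\[
\per_\gamma:\Lie(A^\vee)\otimes_\Q\C\longrightarrow\C .
\]
We fix $\gamma\in H_A$ generating $T$ over $\fA_p$. Then $\per_\gamma$ is non-zero on each of the lines $\Lie(A^\vee)_\sigma$. We write $\log:A^\vee(K\otimes\Q_p)\to\Lie(A^\vee)\otimes_\Q\Q_p$ for the $p$-adic logarithm.

\subsection{Two pairings}\label{subsec:pairings}

In this subsection $A$ is any abelian variety over a number field $B$. A point $Q$ of $A^\vee$ is the class of an extension $0\to\mathbb{G}_m\to\cE_Q\to A\to0$. For each place $w$, the map $\log|\cdot|_w$ extends uniquely to a continuous homomorphism $\nu_w:\cE_Q(B_w)\to\R$. The N\'eron--Tate pairing over $B$ is
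\begin{equation}\label{eq:height}
h(P,Q)=\sum_w\nu_w(\tilde P),
\end{equation}
where $\tilde P\in\cE_Q(B)$ is any lift of $P\in A(B)$. Let $\partial_Q$ be the boundary map of $0\to\Z_p(1)\to T_p\cE_Q\to T_pA\to0$. We normalize the local Tate pairing by
\begin{equation}\label{eq:tate}
\langle x,Q\rangle_p=-\sum_{w\mid p}\inv_w(\partial_Qx),\qquad x\in\rH^1(B\otimes\Q_p,T_pA),\quad Q\in A^\vee(B\otimes\Q_p).
\end{equation}
Both pairings satisfy the projection formula for homomorphisms and for field extensions, and we extend them $\C$-bilinearly. Kummer maps are denoted by $\delta$, or omitted.

Suppose $A$ is the Jacobian of a curve with a rational point. A divisor $b$ of degree zero defines an extension $\cE_b$. Its points are generated by $\mathbb{G}_m$ and the degree zero divisors prime to $b$, with ${\rm div}(u)$ identified with $u(b)$. We use $b\mapsto\cE_b$ to identify $A$ with $A^\vee$. Then $\nu_w(a)$ is N\'eron's local symbol $\langle a,b\rangle_w$, and $h$ is the pairing used in \cite{GZ}.

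\subsection{Elliptic units}\label{subsec:units}

Let $S$ be a finite set of rational primes containing $p$, at least one other prime, the primes ramified in $K$, and those below the bad primes of $A$. Put $\cO_S=\cO_K[1/S]$. Let $\ff$ be an ideal whose prime divisors are exactly those above $S\smallsetminus\{p\}$. We take it so divisible that $\cO_K^\times$ injects into $(\cO_K/\ff)^\times$ and that $G_K$ acts on $T$ through $\cG=\Gal(K(\ff p^\infty)/K)$. Put
\[
\Lambda=\Z_p[\![\cG]\!],\qquad \mathbf{T}=\Lambda(1),\qquad C=R\Gamma(\cO_S,\mathbf{T}),
\]
where $g\in G_K$ acts on $\Lambda$ as multiplication by $g^{-1}$. The complex $C$ is perfect of amplitude $[0,2]$, and its formation commutes with base change.

Let $\fa\neq(1)$ be an ideal prime to $6\ff p$. For a fractional ideal $\fb$, let $\theta_\fb$ be the canonical function on $\C/\fb$ with divisor $N\fa\cdot(0)-(\fa^{-1}\fb/\fb)$ of \cite[\S15.4]{Kato}. The elliptic units $u_{\fm}=\theta_{\fm}(1)^{-1}\in K(\fm)^\times$ for $\fm=\ff p^n$ are norm-compatible, and define a class ${}_\fa z\in\rH^1(C)$. The element
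\[
z=(N\fa-\sigma_\fa)^{-1}\,{}_\fa z\in\rH^1(C)\otimes_\Lambda{\rm Frac}(\Lambda)
\]
is independent of $\fa$ \cite[\S15.5]{Kato}. There is a unique ring homomorphism $\Lambda\to\fA_p$ for which $1\otimes(e^{2\pi i/p^n})_n\mapsto\gamma$ defines a $G_K$-isomorphism $\mathbf{T}\otimes_\Lambda\fA_p\simeq T$. It sends $N\fa-\sigma_\fa$ to $N\fa\,(1-\lambda(\fa)^{-1})\in L^\times$, so $z$ specializes to a class
\[
z_\gamma\in\rH^1(\cO_S,V).
\]

Now let $\ell\notin S$ be a prime and let $F\neq\Q$ be a real subfield of $\Q(\mu_\ell)$. Replacing $\ff$ by $\ff\ell$, we obtain in the same way $z_{\gamma,F}\in\rH^1(KF,V)$, unramified outside $S\cup\{\ell\}$. The norm relations give
\begin{equation}\label{eq:norm}
\Cor_{KF/K}z_{\gamma,F}=\prod_{v\mid\ell}\bigl(1-\lambda(v)Nv^{-1}\bigr)\cdot z_\gamma .
\end{equation}
If $\sigma_\fa$ is trivial on $F$, then $N\fa\,(1-\lambda(\fa)^{-1})z_{\gamma,F}$ comes from $\rH^1(KF,T)$. So for such $F$ the denominator of $z_{\gamma,F}$ is bounded independently of $F$.

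For $g\in\Gal(F/\Q)$ let $L_{S\ell}(g,s)=\sum\lambda(\fb)N\fb^{-s}$, summed over the ideals prime to $S$ and $\ell$ with $\sigma_\fb|_F=g$. Its value at $s=1$ lies in $L\otimes\R$, as does that of the $S$-truncated $L$-function $L_S(\lambda,s)$. If $p$ splits completely in $F$, then $F\subset\Q_p$, and we write $\loc$ for restriction along this inclusion.

\begin{thm}[Kato]\label{thm:ERL}
Suppose that $p$ splits completely in $F$. For all $Q\in A^\vee(K\otimes\Q_p)$ and $g\in\Gal(F/\Q)$,
\[
\langle z_\gamma,Q\rangle_p=\per_\gamma\bigl(L_S(\lambda,1)\log Q\bigr),\qquad
\langle\loc(gz_{\gamma,F}),Q\rangle_p=\per_\gamma\bigl(L_{S\ell}(g,1)\log Q\bigr),
\]
up to one universal sign, which we absorb into $z$.
\end{thm}

\begin{proof}
This is \cite[Prop.~15.9]{Kato} for $r=1$, applied to each simple factor of $L$, with $V=\rH^1(A^\vee_{\overline K},\Q_p(1))$; see also \cite{BuF}. That result says that the dual exponential of $z_{\gamma,F}$ is a $KF$-rational differential $\omega$ on $A^\vee$, and that $g\omega$ is the $(1,0)$-part of the real class $\per_\gamma\circ L_{S\ell}(g,1)$. The pairing is given by the trace of $(g\omega)(\log Q)$ from $K\otimes\Q_p$ to $\Q_p$. Over $\R$ this trace adds to $g\omega$ its complex conjugate, and so recovers the real class. The same applies to $z_\gamma$.
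\end{proof}

\subsection{The conjecture}\label{subsec:ETNC}

Let an order $\fA$ in a semisimple $\Q$-algebra act on an abelian variety, with projective first homology. The conjecture of \cite{BF01} has two parts: the equality of Mordell--Weil ranks and orders of vanishing in each component, and the vanishing of an element $T\Omega\in K_0(\fA,\R)$. We use the following formal properties (see \cite[\S\S3.4, 4.2--4.4]{BF01}, and \cite{Fl} for (b)).
\begin{itemize}
\item[(a)] $T\Omega$ is invariant under isogeny and Weil restriction. It is compatible with extension of the order, and with restriction to a subring over which $\fA$ is projective.
\item[(b)] The image $T\Omega_p$ of $T\Omega$ in $K_0(\fA_p,\C_p)$ lies in the subgroup $Z(\fA\otimes\C_p)^\times/{\rm Nrd}(\fA_p^\times)$, where $Z$ denotes the centre.
\item[(c)] For commutative orders and for group rings, $T\Omega=0$ if and only if $T\Omega_p=0$ for all $p$ and all isomorphisms $\C\simeq\C_p$.
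\end{itemize}

Return to $(A,\fA)$ as in Theorem~\ref{thmC}, and put $r_\sigma=\ord_{s=1}L(\lambda_\sigma,s)$. Suppose that $\sha(A/K)[p^\infty]$ is finite and that $\dim A(K)_\sigma=r_\sigma\le1$. The pairing \eqref{eq:tate} gives the Poitou--Tate sequence
\[
0\to A(K)_\sigma\to\rH^1(\cO_S,V)_\sigma\to\Lie(A^\vee)_\sigma^*\xrightarrow{\log^*}A^\vee(K)_\sigma^*\to\rH^2(\cO_S,V)_\sigma\to0,
\]
and hence an isomorphism
\[
\Det^{-1}R\Gamma(\cO_S,V)_\sigma\simeq\det A(K)_\sigma\otimes\det A^\vee(K)_\sigma\otimes\Lie(A^\vee)^*_\sigma .
\]
Trivialize the product of the first two factors by $h$, and let $\eta_\sigma$ be the element corresponding to $L_S^{(r_\sigma)}(\lambda_\sigma,1)\cdot\per_\gamma$. After Artin--Verdier duality, the equality $T\Omega_p=0$ is the statement that
\begin{equation}\label{eq:ETNC}
\text{$(\eta_\sigma)_\sigma$ is an $\fA_p$-basis of $\Det^{-1}_{\fA_p}R\Gamma(\cO_S,T)$}
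\end{equation}
(compare \cite[\S2]{BKS} and \cite[\S2]{BuF}). If $\rH^2(\cO_S,V)=0$, then $\eta_\sigma$ is the element of the line $\rH^1(\cO_S,V)_\sigma$ characterized by
\begin{equation}\label{eq:eta}
\begin{aligned}
\langle\eta_\sigma,Q\rangle_p&=L_S(\lambda_\sigma,1)\per_\gamma(\log Q)&&\text{for }Q\in A^\vee(K\otimes\Q_p)_\sigma,&&\text{if }r_\sigma=0,\\
h(\eta_\sigma,Q)&=L_S'(\lambda_\sigma,1)\per_\gamma(\log Q)&&\text{for }Q\in A^\vee(K)_\sigma,&&\text{if }r_\sigma=1.
\end{aligned}
\end{equation}

\begin{rem}
The duality isomorphisms in the conjecture depend on sign conventions. Reversing the relative sign of \eqref{eq:height} and \eqref{eq:tate} multiplies $\eta_\sigma$ by $(-1)^{r_\sigma}$. This has no effect over a maximal order, but it can have one in general. All our statements refer to the normalization above.
\end{rem}

\section{Proof of the equivariant Main Conjecture}\label{sec:IMC}

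\subsection{Statement of the result}

Write $\cG=\Delta\times\Gamma$ with $\Delta$ finite and $\Gamma\simeq\Z_p^2$. For a character $\chi$ of $\Delta$ put $\Lambda_\chi=\Z_p[\chi][\![\Gamma]\!]$ and $C_\chi=C\otimes^{\mathbf L}_\Lambda\Lambda_\chi$, and let $z_\chi$ be the image of $z$. We start from \cite[Thm.~5.2]{JLK}, which holds for every $p$. It says that $\rH^1(C_\chi)$ has rank one, $z_\chi\neq0$, $\rH^2(C_\chi)$ is torsion, and
\begin{equation}\label{eq:JLK}
\Det^{-1}_{\Lambda_\chi}C_\chi=\Lambda_\chi\cdot z_\chi\quad\text{inside }\rH^1(C_\chi)\otimes{\rm Frac}(\Lambda_\chi).
\end{equation}
(Enlarging $S$ multiplies both sides by the same Euler factors.)

\begin{thm}\label{thm:IMC}
For every prime $p$ we have $\Det_\Lambda^{-1}C=\Lambda\cdot z$.
\end{thm}

\subsection{Elliptic units modulo $p$-th powers}

Let $\fp\mid p$ be a prime of $K$, and let $\fm$ be a multiple of $\ff$ prime to $\fp$. The elliptic curve $E=\C/\fm$, with its torsion point $1$, has a canonical model over $K(\fm)$. This model has good reduction above $\fp$, and $K(\fm\fp^n)\subset K(\fm)(E[\fp^n])$ (see \cite[II.1]{dS} and \cite[\S15.3]{Kato}). Let $W$ be the ring of integers of the completed maximal unramified extension of $K_\fp$. Over $W$ the formal group of $E$ is a Lubin--Tate $\cO_\fp$-module. Let $t$ be a parameter for it, and let $\bar E/\overline{\F}_p$ be the special fibre of $E$.

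\begin{lemma}\label{lem:sinnott}
Let $v_1,\dots,v_r\in\cO_\fp^\times$ be distinct modulo $K^\times$, and let $R_1,\dots,R_r$ be rational functions on $\bar E$, regular at $0$. If $\sum_iR_i([v_i]t)=0$ in $\overline{\F}_p[\![t]\!]$, then each $R_i$ is constant.
\end{lemma}

\begin{proof}
Let $Z\subset\bar E^r$ be the Zariski closure of the formal curve $([v_i]t)_i$. It is integral. It is also a subgroup, because the curve is a formal subgroup and $\overline{\F}_p[\![t]\!]\otimes\overline{\F}_p[\![t']\!]$ injects into $\overline{\F}_p[\![t,t']\!]$. The projections $\pi_i:Z\to\bar E$ are surjective, and $\sum_iR_i\circ\pi_i=0$.

Let $Z_i$ be the reduced identity component of $\ker\pi_i$. If $Z_i=Z_j$, then $n\pi_j=\beta\pi_i$ for some integer $n>0$ and some $\beta\in\End(\bar E)$. On the formal group $\beta=[nv_j/v_i]$, so $\beta$ commutes with $\cO_K$. Since $K$ is its own centralizer in $\End(\bar E)\otimes\Q$, we get $v_j/v_i\in K$, that is, $i=j$.

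The components of the polar divisor of $R_i\circ\pi_i$ are translates of $Z_i$. Hence no pole can cancel in the sum, and so no $R_i$ has a pole.
\end{proof}

\begin{prop}\label{prop:indep}
Take $\fa$ prime, and prime to $\fm$. Let $g_1,\dots,g_r\in\Gal(K(\fm\fp^\infty)/K)$ be distinct, and let $m_i\in\Z$. If $\prod_ig_i(u_{\fm\fp^n})^{m_i}$ is a $p$-th power in $K(\fm\fp^n)$ for all $n\geq1$, then $p$ divides every $m_i$.
\end{prop}

\begin{proof}
Choose a generator $\pi\equiv1\pmod{\fm}$ of some power of $\fp$. Write $\mathbb{A}^\fp$ for the finite ad\`eles of $K$ away from $\fp$, and $\hat\fm$ for the closure of $\fm$ in $\mathbb{A}^\fp$. Then
\[
E_{\rm tors}=K/\fm=(K_\fp/\cO_\fp)\oplus(\mathbb{A}^\fp/\hat\fm).
\]
The point $\pi^{-j}$ has the form $(w_j,1)$, where $w_j$ generates $E[\pi^j]$, and $u_{\fm\pi^j}^{-1}=\theta_\fm(\pi^{-j})$.

By the main theorem of complex multiplication, $g_i\theta_\fm(\pi^{-j})=\theta_{s_i\fm}(s_i\pi^{-j})$ for any finite id\`ele $s_i$ with Artin symbol $g_i^{-1}$. Write $s_i=(v_i,s_i')$ with $v_i\in K_\fp^\times$. Multiplying the $s_i$ by elements of $K^\times$, we arrange that
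\begin{itemize}
\item each $v_i$ is a unit;
\item $v_i=v_{i'}$ whenever $v_i/v_{i'}\in K$;
\item $s_i\fm\supset\fm$ for all $i$.
\end{itemize}
Then $\Theta_i(x)=\theta_{s_i\fm}(x+s_i')$ is a rational function on $E$ over ${\rm Frac}(W)$, and $g_i(u_{\fm\pi^j})^{-1}=\Theta_i(v_iw_j)$. The divisor of $\Theta_i$ is supported on $\mathbb{A}^\fp/\hat\fm$, a subgroup on which reduction is injective. Its multiplicity at $x$ is $\varphi(x/s_i')$, where
\[
\varphi=N\fa\cdot\mathbf{1}_{-1+\hat\fm}-\mathbf{1}_{-1+\fa^{-1}\hat\fm}.
\]

The series $\Theta(t)=\prod_i\Theta_i([v_i]t)^{m_i}$ is a constant multiple of a unit of $W[\![t]\!]$. Its values at the points $t_j=t(w_j)$ are products of elliptic units, so it is itself a unit. By hypothesis $\Theta(t_j)$ is a $p$-th power in $W[t_j]$. Now $t_j$ is a root of an Eisenstein polynomial of some degree $d_j$, and $d_j\to\infty$. So the reduction $\bar\Theta\in\overline{\F}_p[\![t]\!]$ is a $p$-th power modulo $t^{d_j}$ for all $j$, and ${\rm dlog}\,\bar\Theta=0$.

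Group the terms of ${\rm dlog}\,\bar\Theta$ according to the value $v$ of $v_i$, and divide by an invariant differential. By Lemma~\ref{lem:sinnott}, each form $\sum_{v_i=v}m_i\,{\rm dlog}\,\bar\Theta_i$ is holomorphic. Taking residues gives
\[
\sum_{v_i=v}m_i\,\varphi(x/s_i')\equiv0\pmod p\qquad\text{for all }x\in\mathbb{A}^\fp .
\]
The $s_i'$ in this sum are distinct modulo $\prod_{\fq\neq\fp}U_\fq$, where $U_\fq$ is the group of local units congruent to $1$ modulo $\fm$.

The function $\varphi$ is a product of local functions $\varphi_\fq$. These are $\mathbf{1}_{-U_\fq}$ for $\fq\mid\fm$, the function $N\fa\cdot\mathbf{1}_{\cO_\fa}-\mathbf{1}_{\fa^{-1}\cO_\fa}$ for $\fq=\fa$, and $\mathbf{1}_{\cO_\fq}$ otherwise. Modulo $p$, the translates of $\varphi_\fq$ under $K_\fq^\times/U_\fq$ have disjoint or strictly nested supports, so they are linearly independent. The same then holds for the translates of $\varphi$, and the proposition follows.
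\end{proof}

\subsection{Proof of Theorem~\ref{thm:IMC}}

We first show that the classes $g\cdot{}_\fa z$ for $g\in\Delta$ are linearly independent in
\[
\rH^1(\cO_S,\mathbf{T}/p)\subset\varprojlim_nK(\ff p^n)^\times\otimes\F_p .
\]
If $p$ does not split in $K$, this is Proposition~\ref{prop:indep} with $\fm=\ff$. If $p=\fp\overline{\fp}$ splits, take $\fm=\ff\overline{\fp}^m$ with $m\geq1$ so large that $\Delta$ acts faithfully on $K(\fm\fp^\infty)$, and apply the proposition after taking norms to this field.

The ring $\Lambda$ is Cohen--Macaulay, so it suffices to prove the theorem after localizing at each prime $\fq$ of height one. If $p\notin\fq$, then $\Lambda_\fq$ is a localization of some $\Lambda_\chi$, and \eqref{eq:JLK} applies.

Suppose $p\in\fq$. Then $\fq$ is the kernel of $\Lambda\to\Lambda_\chi/p=\F[\![\Gamma]\!]$, for a character $\chi$ of order prime to $p$ and a finite field $\F$. The element $N\fa-\sigma_\fa$ is not in $\fq$, because $\sigma_\fa$ has infinite order. Multiplication by $\sum_{g\in\Delta}\chi(g)^{-1}g$ on $\Lambda\otimes\F$ factors through $\Lambda_\chi/p$. By the first paragraph, ${}_\fa z$ therefore has non-zero image in $\rH^1(C_\chi/p)$.

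The module $\rH^1(C_\chi/p)$ is torsion-free. Indeed, for a non-zero $x$ in the maximal ideal of $\F[\![\Gamma]\!]$, its $x$-torsion is a quotient of the Galois invariants of a twist of $\F[\![\Gamma]\!]/x$. These invariants have finite length, so they vanish, since $\F[\![\Gamma]\!]/x$ has depth one.

Hence $z$ has non-zero image in $\rH^1$ of the fibre of $C$ at $\fq$. As $\rH^0$ of this fibre vanishes, $z_\chi$ generates the localization of $\rH^1(C_\chi)$ at $(p)$. By \eqref{eq:JLK}, the localization of $\rH^2(C_\chi)$ at $(p)$ is zero. So the fibre of $C$ at $\fq$ is a line in degree one, spanned by $z$. It follows that $C_\fq\simeq\Lambda_\fq[-1]$ with basis $z$. \qed

\begin{cor}\label{cor:basis}
We have $z_{\gamma,\sigma}\neq0$ if and only if $\rH^2(\cO_S,V)_\sigma=0$, and in that case $z_{\gamma,\sigma}$ spans $\rH^1(\cO_S,V)_\sigma$. If this holds for all $\sigma$, then $z_\gamma$ is an $\fA_p$-basis of $\Det^{-1}_{\fA_p}R\Gamma(\cO_S,T)$.
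\end{cor}

\begin{proof}
By base change, the basis $z$ of $\Det^{-1}_\Lambda C$ gives a basis $\mathbf{z}$ of $\Det^{-1}_{\fA_p}R\Gamma(\cO_S,T)$. Let $\fq$ be the kernel of $\Lambda\to\fA_p\xrightarrow{\sigma}\C_p$. Since $\rH^0(\cO_S,V)=0$, the complex $C_\fq$ is represented by a map $\Lambda_\fq^{n+1}\to\Lambda_\fq^n$ in degrees $1$ and $2$. Its signed maximal minors define a map $\Det^{-1}C_\fq\to\rH^1(C_\fq)$ that commutes with base change. Over a field, this map is the canonical isomorphism if $\rH^2=0$, and is zero otherwise. By Theorem~\ref{thm:IMC}, its specialization at $\sigma$ sends $\mathbf{z}_\sigma$ to $z_{\gamma,\sigma}$.
\end{proof}

\section{Tame heights}\label{sec:heights}

\subsection{Auxiliary data}\label{subsec:aux}

Let $f=\sum a_nq^n$ be a newform of weight $2$ on $\Gamma_0(N)$ with $\ord_{s=1}L(f,s)=1$. Put $J=J_0(N)$, and let $V_f$ be the $f$-part of $V_pJ\otimes\C_p$.

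By \cite{FH}, there is an imaginary quadratic field $K'$ of odd discriminant $D<-4$, with quadratic character $\varepsilon$, such that every prime dividing $N$ splits in $K'$ and $L(f,\varepsilon,1)\neq0$. Let $H'$ be its Hilbert class field. Let $y$ be the sum of the $\Gal(H'/K')$-conjugates of a Heegner point of discriminant $D$ on $X_0(N)$, and put
\[
y_\infty=y-\deg(y)(\infty),\qquad y_0=y-\deg(y)(0).
\]
These divisors have the same class $Y$ in $J(K')\otimes\C$. Let $Y_f$ be its $f$-part. The Gross--Zagier formula \cite[I, \S6]{GZ} reads
\begin{equation}\label{eq:GZ}
h^{K'}(Y_f,Y_f)=c_f\,L'(f,1)L(f,\varepsilon,1),\qquad c_f=\frac{\sqrt{|D|}}{8\pi^2(f,f)},
\end{equation}
where $(f_1,f_2)=\int_{\Gamma_0(N)\backslash\mathfrak{H}}f_1\bar f_2\,dx\,dy$, and a superscript on a height indicates the base field. Since $f$ has root number $-1$, we have $Y_f\in J(\Q)\otimes\C$. By Kolyvagin--Logachev \cite{KL},
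\begin{equation}\label{eq:KL}
\text{the Bloch--Kato Selmer group of $V_f$ over $\Q$ is $\C\cdot Y_f$.}
\end{equation}

Fix a finite set of primes $\Sigma$ containing $S$ and the primes dividing $ND$.

\begin{defi}
A sequence of primes $\ell_k\notin\Sigma$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] $\ell_k$ splits completely in $KH'(\mu_{2p^k},q^{1/p^k}:q\in\Sigma)$;
\item[(ii)] $e_k=\#J(\F_{\ell_k})$ converges in $\Z_p$ to some $e\neq0$, and $a_{\ell_k}$ converges in $\C_p$ to some $a\notin\{2,-1\}$.
\end{itemize}
\end{defi}

For sequences in $\C_p$, we write $x_k\approx x_k'$ if $x_k-x_k'\to0$. This also makes sense for $x_k\in\Z/p^k$, using arbitrary lifts to $\Z_p$. A sequence $x_k\in\Z/p^k$ killed by a fixed non-zero integer satisfies $x_k\approx0$.

Let $(\ell_k)$ be admissible; we often write $\ell$ for $\ell_k$. Let $F_k\subset\Q(\mu_\ell)$ be the subfield of degree $p^k$. It is real, and every prime in $\Sigma$ splits completely in it. Put $G_k=\Gal(F_k/\Q)$, and write $[n]\in G_k$ for the image of $n\in(\Z/\ell)^\times$. Fix an isomorphism $\kappa:G_k\to\Z/p^k$. Define a homomorphism $\lg:\Q^\times\to\Z/p^k$ by $\lg(n)=\kappa([n])$ for $\ell\nmid n$, and $\lg(\ell)=0$.

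The local characters $\rho_v=-\kappa\circ{\rm rec}_v$ satisfy $\sum_v\rho_v=0$ on $\Q^\times$. They vanish for $v\in\Sigma\cup\{\infty\}$. For a prime $q\neq\ell$ we have $\rho_q(x)=-\ord_q(x)\lg(q)$, which is the analogue of $\log|x|_q$.

\subsection{The height pairing}\label{subsec:tame}

Let $B$ be $\Q$ or $K'$, and let $Q\in J(B)$. For a place $w$ of $B$ above $v$, put $\rho_w=\rho_v\circ N_{B_w/\Q_v}$. We define a homomorphism $\nu_{k,w}:\cE_Q(B_w)\to\Z/p^k$ extending $e_k\rho_w$.
\begin{itemize}
\item If $v\in\Sigma\cup\{\infty\}$, it is zero.
\item If $v\notin\Sigma\cup\{\ell,\infty\}$, then $\cE_Q$ extends to a semi-abelian scheme over $\cO_w$. We take the unique extension of $e_k\rho_w$ that vanishes on the integral points. This is $e_k\nu_w$ with $\log v$ replaced by $\lg v$.
\item If $v=\ell$, then $B_w=\Q_\ell$, and the kernel of reduction $J^1\subset J(\Q_\ell)$ is uniquely $p$-divisible. So $\rho_\ell$ extends uniquely to a homomorphism $\nu^1$ on the preimage of $J^1$ in $\cE_Q(\Q_\ell)$. We put $\nu_{k,w}(x)=\nu^1(e_kx)$.
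\end{itemize}
Set $h_k^B(P,Q)=\sum_w\nu_{k,w}(\tilde P)$. This is a multiple of the Mazur--Tate pairing \cite{MT}. By the uniqueness statements, it is bi-additive and satisfies the projection formula. In particular, $T_m$ is self-adjoint for $(m,N)=1$, and $h_k^{K'}=2h_k^{\Q}$ on $J(\Q)$, just as for $h$. We write $h_k=h_k^\Q$. Up to $\approx$, these pairings extend bilinearly to $J(B)\otimes\C_p$.

\subsection{Non-vanishing}

\begin{prop}\label{prop:nonvanishing}
There is an admissible sequence for which $h_k(Y_f,Y_f)\not\approx0$.
\end{prop}

\begin{proof}
Let $O$ be the ring of integers of $\C_p$, and let $Y_0\in J(\Q)\otimes O$ be a non-zero multiple of $Y_f$. Choose Kummer cocycles $t_P:G_\Q\to T_pJ$, linear in $P$ on a torsion-free subgroup of finite index in $J(\Q)$. Scaling $Y_0$, we obtain a cocycle $t=t_{Y_0}$. Trivialize $\Z_p(1)$ as a module, and write $\{\ ,\ \}$ for the Weil pairing.

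\emph{Step 1: the polar part of the height.} Let $\phi$ be a Frobenius element at $\ell$, and let $P,Q\in J(\Q)$. Choose $\tilde P$ integral at $\ell$. Evaluating Kummer cocycles at $\phi$ identifies $\cE_Q(\F_\ell)\otimes\Z_p$ with $T_p\cE_Q/(\phi-1)$. In suitable coordinates $T_p\cE_Q=\Z_p\oplus T_pJ$, we have
\[
\phi(x_0,x)=(\ell x_0\pm\{t_Q(\phi),\phi x\},\ \phi x),
\]
and $\tilde P$ reduces to a class $(x_0,t_P(\phi))$. Then $e_k\tilde P$ reduces to the element
\[
e_k\bigl(x_0\mp\{t_Q(\phi),\phi(\phi-1)^{-1}t_P(\phi)\}\bigr)\in\Z_p/(\ell-1)\simeq\F_\ell^\times\otimes\Z_p .
\]
All the local terms of $h_k$ away from $\ell$ are divisible by $e_k$. By bilinearity, for large $k$ there is $u_k\in\Z_p^\times$ with
\begin{equation}\label{eq:polar}
e_k^{-1}h_k(Y_0,Y_0)\equiv u_k\,w(\phi)\pmod O,\qquad w(\phi):=\{t(\phi),\phi(\phi-1)^{-1}t(\phi)\}.
\end{equation}

\emph{Step 2: an element with no fixed vector.} Let $\Omega=KH'(\mu_{p^\infty},q^{1/p^\infty}:q\in\Sigma)$. We claim that $G_\Omega$ has infinite image on each irreducible $G_\Q$-constituent $V'$ of $V_pJ\otimes\C_p$. Every small open subgroup of $\Gal(\Omega/\Q)$ is solvable, and its abelianization is cyclotomic up to a finite group. So if the claim failed, an open subgroup of $G_\Q$ would act on a line in $V'$ by a Hodge--Tate character of the cyclotomic extension. Up to a character of finite order this is an integral power of the cyclotomic character, which is impossible in weight $-1$.

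Let $\mathfrak{g}$ be the Lie algebra of the image of $G_\Omega$ in ${\rm Aut}(T_pJ)$. On the plane $V'$ it acts non-trivially and with trace zero. The action is semisimple, as $G_\Omega$ is normal in $G_\Q$. By Engel's theorem, $\det(X|V')$ is a non-zero polynomial in $X\in\mathfrak{g}$. Hence some $X\in\mathfrak{g}$ is invertible on $V_pJ$. Scaling $X$, we find $\tau_0\in G_\Omega$ that acts as $\exp X$ and satisfies $\tau_0^{p^j}\to1$.

\emph{Step 3: choice of the primes.} The class of $t$ in $\rH^1(\Q,V_f)$ is non-zero. It stays non-zero over $\Q(J[p^\infty])$, since $\rH^1(\Q(J[p^\infty])/\Q,V_pJ)=0$ \cite{Ser}. It stays non-zero over $\Omega'=\Omega(J[p^\infty])$, because an open subgroup of $\Gal(\Omega'/\Q(J[p^\infty]))$ embeds equivariantly in a power of $\Z_p(1)$.

Thus $t(G_{\Omega'})$ is a non-zero $G_\Q$-stable subgroup of $V_f$, and so it spans $V_f$. A group is not the union of two proper subgroups, so there is $\tau_1\in G_{\Omega'}$ such that $t_1=t(\tau_1)$ lies in neither eigenline of $X$. For $\tau=\tau_1\tau_0^{p^j}$ we have
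\[
p^jw(\tau)\longrightarrow\{t_1,X^{-1}t_1\}\neq0\qquad(j\to\infty).
\]
Fix $j$ so large that $w(\tau)\notin O$ and that the trace of $\tau$ on $V_f$ is not $-1$. This trace is not $2$, and $\det(\tau-1\,|\,T_pJ)\neq0$.

By the Chebotarev theorem, there are primes $\ell_k$ satisfying (i) whose Frobenius elements converge to $\tau$ on the field generated over $\Omega$ by the $p$-power division points of $J(\Q)$. This sequence is admissible, and \eqref{eq:polar} gives the result.
\end{proof}

\subsection{A formula of Rubin type}

\begin{prop}\label{prop:rubin}
Let $x_k\in\rH^1(F_k,T_pJ)$ be unramified outside $\Sigma\cup\{\ell_k\}$, and suppose that $\Cor_{F_k/\Q}x_k=\delta P_k$ with $P_k\in J(\Q)\otimes\Z_p$. Then for each $Q\in J(\Q)$,
\[
h_k(P_k,Q)\approx-e_k\sum_{g\in G_k}\kappa(g)\,\langle\loc(gx_k),Q\rangle_p .
\]
\end{prop}

\begin{proof}
Put $n=p^k$. We compute modulo $n$, so we may take $P_k\in J(\Q)$, with a lift $\tilde P\in\cE_Q(\Q)$. For each place $v$ write, additively,
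\[
e_k\tilde P=N_{F_k/\Q}(y_v)+b_v,\qquad y_v\in\cE_Q(F_k\otimes\Q_v),\quad b_v\in\Q_v^\times,
\]
with the following choices.
\begin{itemize}
\item For $v\in\Sigma\cup\{\infty\}$, let $y_v$ be $e_k\tilde P$ at one place above $v$ and zero at the others. For $v=p$, use the place given by $F_k\subset\Q_p$.
\item For $v=\ell$, let $y_v\in\cE_Q(\Q_\ell)$ lift $n^{-1}e_kP_k\in J^1$.
\item For the other $v$, take $y_v$ integral. This is possible because norms on $J$ are surjective in unramified extensions.
\end{itemize}
In every case $\nu_{k,v}(\tilde P)=\rho_v(b_v)$.

Let $R=(\Z/n)[X]/(X^2)$, with $g\in G_\Q$ acting by $1-\kappa(g)X$. For a Galois module $M$, Shapiro's lemma gives a map ${\rm sh}:\rH^1(F_k,M)\to\rH^1(\Q,M\otimes R)$, and likewise locally. Modulo $X$ it is corestriction, and at $p$ it is
\begin{equation}\label{eq:shapiro}
x\longmapsto\sum_g\loc(gx)\otimes(1-\kappa(g)X).
\end{equation}
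Consider the module
\[
M=(\cE_Q[n]\otimes R)/X\mu_n=\cE_Q[n]\times_{J[n]}(J[n]\otimes R),
\]
and the boundary map $\beta:\rH^1(\,\cdot\,,M)\to\rH^2(\,\cdot\,,\mu_n)$ given by the first description. The kernel of $M\to J[n]$ is $\mu_n\oplus XJ[n]$. On a class coming from a pair $(u,u')$ in the cohomology of this kernel, a cocycle computation gives
\[
\beta(u,u')=-\kappa\cup u+\partial_Qu'.
\]
By local class field theory, $\inv_v(-\kappa\cup\delta b)=\rho_v(b)$ for $b\in\Q_v^\times$.

The classes $\delta(e_k\tilde P)$ and ${\rm sh}(e_kx_k)$ agree in $\rH^1(\Q,J[n])$, so they come from one class $m\in\rH^1(\Q,M)$. Let $m_v\in\rH^1(\Q_v,M)$ be the image of ${\rm sh}(\delta y_v)$. Then $\beta(m_v)=0$. The difference $m-m_v$ vanishes in $\rH^1(\Q_v,J[n])$, so it comes from a pair $(u_v,u_v')$. Writing $\bar y_v$ for the image of $y_v$ in $J$, we have
\[
u_v-\delta b_v\in\partial_Q\rH^0(\Q_v,J[n]),\qquad Xu_v'={\rm sh}(e_kx_k-\delta\bar y_v).
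\]
We now evaluate $\inv_v\beta(m)-\rho_v(b_v)$.
\begin{itemize}
\item For $v\notin\Sigma\cup\{\ell,\infty\}$ it is zero, since $\kappa$, $\cE_Q[n]$, $u_v-\delta b_v$ and $u_v'$ are all unramified.
\item For $v\in\Sigma\cup\{\ell,\infty\}$ with $v\neq p$, it is killed by a fixed integer. Indeed, for finite $v$ the groups $\rH^i(\Q_v,J[n])$ have order at most $\#J(\Q_v)[p^\infty]^2$, which for $v=\ell$ is bounded by admissibility. At $\infty$ it is killed by $2$.
\item For $v=p$ it is $-\langle u_p',Q\rangle_p$, and $u_p'=-e_k\sum_g\kappa(g)\loc(gx_k)$ by \eqref{eq:shapiro}.
\end{itemize}
Since $\sum_v\inv_v\beta(m)=0$ and $\sum_v\rho_v(b_v)=h_k(P_k,Q)$, the proposition follows.
\end{proof}

\section{Formula for the zeta element in analytic rank one}\label{sec:GZ}

We keep the notation of \S\ref{sec:heights}. For $x=\sum_gx_g\,g$ in a group ring of $G_k$, put
\[
\dot x=-\sum_g\kappa(g)x_g,
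\]
using fixed integer lifts of the $\kappa(g)$, and write $\mathbf{1}(x)=\sum_gx_g$. For sequences with bounded coefficients in $\C_p$ we have
\begin{equation}\label{eq:leibniz}
(xx')\dot{}\approx\dot x\,\mathbf{1}(x')+\mathbf{1}(x)\,\dot x'.
\end{equation}

Define $\Xi_k,\Xi_k^\varepsilon\in\C[G_k]$ by
\[
\chi(\Xi_k)=L_{\{\ell\}}(f,\chi,1),\qquad\chi(\Xi_k^\varepsilon)=L_{\{\ell\}}(f,\varepsilon\chi,1)
\]
for all characters $\chi$ of $G_k$, where the Euler factor at $\ell$ is removed. By additive Fourier inversion modulo $\ell$, their coefficients are $\Z[\mu_\ell,1/\ell]$-linear combinations of modular symbols of $f$ and $f\otimes\varepsilon$. These symbols lie in a finitely generated subgroup of $\C$. So the coefficients are bounded in $\C_p$, independently of $k$.

\subsection{The analytic kernel}

We recall some notation from \cite[IV, \S\S1--4]{GZ}. For an ideal class $\mathcal{A}$ of $K'$, let $r_{\mathcal A}(j)$ be the number of integral ideals of norm $j$ in $\mathcal A$, with $r_{\mathcal A}(0)=1/2$. Let $\theta=\sum_{\mathcal A,j}r_{\mathcal A}(j)q^j$. For $d\mid n$, put $\varepsilon_{\mathcal A}(n,d)=0$ if $(d,n/d,D)\neq1$. Otherwise put
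\[
\varepsilon_{\mathcal A}(n,d)=\varepsilon_{D_1}(d)\,\varepsilon_{D_2}(-Nn/d)\,\chi_{D_1\cdot D_2}(\mathcal A),
\]
where $D=D_1D_2$ is the factorization into discriminants with $|D_2|=(d,D)$, and $\chi_{D_1\cdot D_2}$ is the genus character. Define a $q$-series with coefficients in $\Q[G_k]$ by
\[
\Phi=-\sum_{m\geq1}q^m\sum_{\substack{j+Nn=m|D|\\ j\geq0,\ n>0,\ \ell\nmid n}}\ \sum_{\mathcal A}r_{\mathcal A}(j)\sum_{d\mid n}\varepsilon_{\mathcal A}(n,d)\,[d^2/n].
\]

Write $U=U_\ell$. For $\varphi\in M_2(\Gamma_0(N\ell))$ put $\pr_f(\varphi)=(\Tr\varphi,f)/(f,f)$, where $\Tr$ is the trace to level $N$. Gauss sums are denoted by $\tau(\chi)$.

\begin{prop}\label{prop:kernel}
We have $\mathbf{1}(\Phi)=0$. For $\chi\neq\mathbf{1}$, the series $\Phi_\chi=\chi(\Phi)$ lies in $M_2(\Gamma_0(N\ell^2))$, and
\[
\pr_f(U\Phi_\chi)=0,\qquad \pr_f(U^2\Phi_\chi)=\ell\,c_f\,\tau(\bar\chi)^2L(f,\chi,1)L(f,\varepsilon\chi,1).
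\]
\end{prop}

\begin{proof}
Since $\varepsilon(N)=1$, we have $\varepsilon_{\mathcal A}(n,n/d)=-\varepsilon_{\mathcal A}(n,d)$ whenever $j>0$ and $r_{\mathcal A}(j)\neq0$ \cite[IV, \S4]{GZ}. For $j=0$ the same holds after summing over $\mathcal A$. This gives the first assertion.

Let $\chi\neq\mathbf{1}$. It is even, and it is trivial on the primes dividing $ND$. Also $\varepsilon_{D_i}(\ell)=1$ for every factorization $D=D_1D_2$.

\emph{Modularity.} Put $W(m,n)=\chi(m/\ell)\chi(n)$ if $\ell\mid m$, and $W(m,n)=0$ otherwise. Insert this weight in the Eisenstein series of \cite[IV, \S2]{GZ}:
\[
E_s^{(D_1)}(z)=\frac12\sum_{\substack{m,n\in\Z\\ D_2\mid m}}W(m,n)\,\frac{\varepsilon_{D_1}(m)\varepsilon_{D_2}(n)}{mz+n}\,\frac{y^s}{|mz+n|^{2s}} .
\]
Without the weight, \cite[IV, Prop.~2.4]{GZ} expresses the trace of $\theta(z)E_s^{(1)}(Nz)$ from level $N|D|$ to level $N$ through the series $E_s^{(D_1)}$. The proof acts on $(m,n)$ by coset representatives, by translations, and by diagonal matrices whose entries involve only primes dividing $ND$. We may take the coset representatives in $\Gamma_0(N\ell^2)$, and then $W$ is invariant under all these substitutions. So the same identity holds with the weight, for the trace $\Tr'$ from level $N|D|\ell^2$ to level $N\ell^2$.

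Next we compute the expansion at $s=0$. For a primitive character $\xi$ of conductor $M>1$ and $z\in\mathfrak{H}$,
\[
\sum_{n\in\Z}\frac{\xi(n)}{Mz+n}=\frac{-2\pi i\,\tau(\xi)}{M}\sum_{t\geq1}\bar\xi(t)e^{2\pi itz}.
\]
Apply this with $\xi=\chi\varepsilon_{D_2}$ and $m=|D_2|\ell c$, noting that $\tau(\xi)=\tau(\chi)\tau(\varepsilon_{D_2})$. The weight removes the constant term of $E_0^{(D_1)}$, and multiplies the term indexed by $(c,t)$ by $\ell^{-1}\tau(\chi)\chi(c)\bar\chi(t)$.

In the expansion of \cite[IV, \S3]{GZ}, this term is the one with $n=|D_2|ct$ and $d=|D_2|c$. For $\varepsilon(N)=1$ it contributes $-2\pi|D|^{-1/2}\,r_{\mathcal A}(j)\varepsilon_{\mathcal A}(n,d)$ to the unweighted trace. Since $\chi(c)\bar\chi(t)=\chi(d^2/n)$, we get
\begin{equation}\label{eq:trace}
\Tr'\bigl(\theta(z)E_0^{(1)}(Nz)\bigr)=\frac{2\pi\,\tau(\chi)}{\ell\sqrt{|D|}}\,\Phi_\chi .
\end{equation}

\emph{The Rankin integral.} Let $i\in\{1,2\}$, and put $f_i(z)=f(\ell^iz)$. Taking the adjoint of $U^i$ gives
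\begin{equation}\label{eq:adjoint}
(\Tr U^i\Phi_\chi,f)=\ell^{2i-1}\int_{\Gamma_0(N\ell^2)\backslash\mathfrak{H}}\Phi_\chi\,\bar f_i\,dx\,dy .
\end{equation}
By \eqref{eq:trace}, we must integrate $\theta(z)E_s^{(1)}(Nz)\bar f_i$ over $\Gamma_0(M\ell^2)\backslash\mathfrak{H}$, where now $M=N|D|$. As in \cite[IV, \S1]{GZ}, we may discard the terms of $E_s^{(1)}$ with $(n,N)>1$, since $f$ is new.

Removing common factors from the remaining terms produces $L_{\{q\mid N\}}(\varepsilon\chi^2,1+2s)$. The coprime pairs that are left are the bottom rows of the cosets
\[
\gamma_u\Gamma_0(M\ell^2),\qquad\gamma_u=\begin{pmatrix}1&0\\ uM\ell&1\end{pmatrix},\quad u\in(\Z/\ell)^\times,
\]
and the weight equals $\chi(u)$ on the coset of $\gamma_u$. We have $\theta|\gamma_u^{-1}=\theta$. So the integral unfolds to
\[
N^sL_{\{q\mid N\}}(\varepsilon\chi^2,1+2s)\sum_u\chi(u)\int_0^\infty\!\!\int_0^1\theta\cdot\overline{f_i|\gamma_u^{-1}}\;y^s\,dx\,dy .
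\]

For $i=1$ we have $f_1|\gamma_u^{-1}=f_1$, so the sum vanishes. For $i=2$, choose $b$ with $ubM\equiv-1\pmod\ell$. The identity
\[
\begin{pmatrix}\ell^2&0\\0&1\end{pmatrix}\gamma_u^{-1}=\begin{pmatrix}\ell&-b\\-uM&(1+ubM)/\ell\end{pmatrix}\begin{pmatrix}\ell&b\\0&\ell\end{pmatrix}
\]
shows that $f_2|\gamma_u^{-1}=\ell^{-2}f(z+b/\ell)$. As $\chi(u)=\bar\chi(b)$, the sum over $u$ replaces $a_n$ by $\ell^{-2}\tau(\bar\chi)\chi(n)a_n$. The value at $s=0$ is therefore
\[
(4\pi)^{-1}\ell^{-2}\,\tau(\bar\chi)L(f,\chi,1)L(f,\varepsilon\chi,1).
\]
Combining this with \eqref{eq:trace}, \eqref{eq:adjoint} and $\tau(\chi)\tau(\bar\chi)=\ell$ gives the result.
\end{proof}

\begin{cor}\label{cor:kernel}
The series $\dot\Phi$ lies in $M_2(\Gamma_0(N\ell^2))$, and
\[
\pr_f\bigl((U^3+U^2)\dot\Phi\bigr)\approx(a+1)(2-a)\,c_f\,L(f,\varepsilon,1)\,\dot\Xi_k .
\]
\end{cor}

\begin{proof}
The series $\dot\Phi$ is a linear combination of the $\Phi_\chi$. On the $f$-isotypic part in level $N\ell$ we have $U^2-a_\ell U+\ell=0$. Since $\pr_f(U\dot\Phi)=0$, it follows that $\pr_f(U^3\dot\Phi)=a_\ell\pr_f(U^2\dot\Phi)$.

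Put $\boldsymbol{\tau}=\sum_be^{2\pi ib/\ell}[b]^{-1}$, summed over $b\in(\Z/\ell)^\times$. Then
\[
\pr_f(U^2\Phi)=\ell\,c_f\,\boldsymbol{\tau}^2\,\Xi_k\,\Xi_k^\varepsilon\quad\text{in }\C[G_k],
\]
by Proposition~\ref{prop:kernel}; both sides vanish at the trivial character. Now apply \eqref{eq:leibniz}, using $\ell\approx1$, $\mathbf{1}(\Xi_k)=0$, $\mathbf{1}(\boldsymbol{\tau})=-1$ and $\mathbf{1}(\Xi^\varepsilon_k)\approx(2-a)L(f,\varepsilon,1)$.
\end{proof}

\subsection{The geometric kernel}

Let $\mathbb{T}$ be the Hecke algebra of level $N$. Lift the map $\mathbb{T}\to\Z/p^k$, $t\mapsto h_k^{K'}(y_\infty,ty_0)$, to a linear form $\mathbb{T}\to\Z$. This gives a cusp form $\Psi\in S_2(\Gamma_0(N),\Z)$ with
\[
a_m(\Psi)\equiv h_k^{K'}(y_\infty,T_my_0)\pmod{p^k},\qquad (\Psi,f)/(f,f)\approx h_k^{K'}(Y_f,Y_f).
\]
Let $\cM$ be the set of integers $m\geq1$ with $(m,N)=1$ and $\varepsilon(m)=-1$. It is stable under multiplication by $\ell$, and $r_{\mathcal A}(m)=0$ for $m\in\cM$.

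\begin{prop}\label{prop:geometric}
For $m\in\cM$, the $m$-th coefficients of $(U-1)^3\Psi$ and $e_k(U^3+U^2)\dot\Phi$ are congruent modulo $p^k$.
\end{prop}

\begin{proof}
For $j,n>0$ and $m\in\cM$, put
\[
B(j,n)=-\sum_{\mathcal A}r_{\mathcal A}(j)\sum_{d\mid n}\varepsilon_{\mathcal A}(n,d)\lg(n/d^2),\qquad I(m)=\sum_{j+Nn=m|D|}B(j,n).
\]
The case $j=0$ does not arise, since $N>1$ is prime to $mD$.

\emph{Places away from $\ell$.} The divisors $y_\infty$ and $T_my_0$ have disjoint supports. By \cite[III, \S9 and V, \S1]{GZ}, the sum of their N\'eron symbols over the finite places of $K'$ is given by the formula for $I(m)$ with $\log$ in place of $\lg$. The logarithms of the primes are linearly independent over $\Q$, and $\lg$ vanishes on $\Sigma\cup\{\ell\}$. Hence the places away from $\ell$ contribute $e_kI(m)$ to $h_k^{K'}(y_\infty,T_my_0)$.

\emph{Places $w\mid\ell$.} Let $b=(T_{m\ell^2}-2T_{m\ell}+T_m)y_0$. We claim that $\nu_{k,w}(y_\infty)=0$ in $\cE_b$. As $\ell$ splits in $K'$, the supports of $y_\infty$ and $b$ have disjoint reductions at $w$ \cite[III, Prop.~7.1]{GZ}.

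By the Eichler--Shimura congruence, $T_\ell$ acts on $\F_\ell$-rational divisors as $1+\ell$. So $T_{\ell^s}$ acts as $1+\dots+\ell^s$, which is $s+1$ modulo $\ell-1$. Hence the reduction $\bar b$ is $\ell-1$ times an $\F_\ell$-rational divisor.

Write $e_ky_\infty=p^ky'+{\rm div}(u)$, with the class of $y'$ in $J^1$. We may choose $y'$ so that its support and that of $b$ have disjoint reductions, and scale $u$ to be a unit at the generic point of the special fibre. Then $u(b)$ is a unit, with reduction $\bar u(\bar b)=1$. So $\nu_{k,w}(y_\infty)=\rho_\ell(u(b))=0$, as claimed.

Thus the $m$-th coefficient of $(U-1)^2\Psi$ is $e_k\bigl(I(m\ell^2)-2I(m\ell)+I(m)\bigr)$ modulo $p^k$.

\emph{Comparison.} Since $\ell$ splits completely in $H'$, we have
\[
B(\ell^ij,\ell^{i'}n)=(i+1)(i'+1)B(j,n)\qquad\text{for }\ell\nmid jn.
\]
Fix $m_0\in\cM$ prime to $\ell$. For $t\geq1$, let $c_t$ be the coefficient of $q^{m_0\ell^t}$ in $\dot\Phi$. Modulo $p^k$, it is the part of $I(m_0\ell^t)$ with $\ell\nmid n$.

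Sort the pairs $(j,n)$ in $I(m_0\ell^s)$ by $i=\min(\ord_\ell j,\ord_\ell n)\leq s$. If $i<s$, the two valuations are equal, and these pairs contribute $(i+1)^2c_{s-i}$. The pairs with $i=s$ contribute a polynomial in $s$ of degree at most $2$. So
\[
I(m_0\ell^s)=\sum_{t=1}^s(s-t+1)^2c_t+(\text{a quadratic polynomial in }s).
\]
The third difference of this sequence is $c_{s+3}+c_{s+2}$, which proves the proposition.
\end{proof}

\subsection{A tame Gross--Zagier formula}

\begin{lemma}\label{lem:projection}
Let $\varphi_k\in M_2(\Gamma_0(N\ell_k))$ have rational coefficients, with $a_m(\varphi_k)\in p^k\Z_p$ for all $m\in\cM$. Then $\pr_f(\varphi_k)\approx0$.
\end{lemma}

\begin{proof}
Put $M=N|D|$ and $\varphi^\flat=\sum_{m\in\cM}a_m(\varphi)q^m$. The operator $\flat$ is half the difference of the twists by the trivial character modulo $M$ and by $\varepsilon$ modulo $M$. So $\varphi_k^\flat$ has level $M^2\ell$. Being a linear combination of translations by elements of $M^{-1}\Z$, the operator $\flat$ commutes with the trace $1+U_\ell W_\ell$ that removes $\ell$ from the level.

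The Atkin--Lehner operator $W_\ell$ preserves $p$-integrality of $q$-expansions, since $\ell\neq p$ \cite{Con}. Hence $(\Tr\varphi_k)^\flat\in p^k\Z_p[\![q]\!]$.

Finally, suppose $\varphi\in M_2(\Gamma_0(N))$ and $\varphi^\flat=0$. Then $\varphi$ and $\varphi\otimes\varepsilon$ have the same coefficients at indices prime to $M$. The newform $f\otimes\varepsilon$ has level $ND^2$, so it does not occur in $\varphi$, and therefore $(\varphi,f)=0$. Thus on the fixed space $M_2(\Gamma_0(N))$, the form $\varphi\mapsto(\varphi,f)$ is a linear combination of finitely many $a_m$ with $m\in\cM$. The lemma follows.
\end{proof}

\begin{thm}\label{thm:GZ}
For every admissible sequence,
\[
(2-a)\,L'(f,1)\,h_k(Y_f,Y_f)\approx e\,h(Y_f,Y_f)\,\dot\Xi_k .
\]
\end{thm}

\begin{proof}
Write $\Tr U^if=t_if$. Then $t_0=\ell+1$, $t_1=\ell a_\ell$ and $t_{i+2}=a_\ell t_{i+1}-\ell t_i$. So $t_i\approx\alpha^i+\alpha^{-i}$, where $\alpha+\alpha^{-1}=a$. Since $(\alpha-1)^3+(\alpha^{-1}-1)^3=(a-2)^2(a+1)$, we get
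\[
\pr_f\bigl((U-1)^3\Psi\bigr)\approx(a-2)^2(a+1)\,h_k^{K'}(Y_f,Y_f).
\]
By Proposition~\ref{prop:geometric} and Lemma~\ref{lem:projection}, the left side is $\approx e_k\pr_f((U^3+U^2)\dot\Phi)$. Apply Corollary~\ref{cor:kernel} and cancel $(a+1)(2-a)$. This gives
\[
(2-a)\,h_k^{K'}(Y_f,Y_f)\approx e\,c_f\,L(f,\varepsilon,1)\,\dot\Xi_k .
\]
Multiply by $L'(f,1)$, use \eqref{eq:GZ}, and divide both heights by $2$.
\end{proof}

\subsection{The zeta element}

We return to the setting of \S\ref{sec:zeta}.

\begin{thm}\label{thm:PR}
Suppose that $\lambda_\sigma$ is self-dual and $r_\sigma=1$. Then $A(K)_\sigma$ is one-dimensional, it contains $z_{\gamma,\sigma}$, and
\[
h(z_{\gamma,\sigma},Q)=L_S'(\lambda_\sigma,1)\,\per_\gamma(\log Q)\qquad\text{for all }Q\in A^\vee(K)_\sigma .
\]
\end{thm}

\begin{proof}
The theta series $f$ of $\lambda_\sigma$ is a newform of weight $2$. By self-duality its character is trivial. We have $L(f,s)=L(\lambda_\sigma,s)$, and $V_f$ is induced from $V_\sigma$.

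By Faltings' isogeny theorem there are $\iota\in\Hom_K(A,J)\otimes\overline{\Q}$ and $\iota'\in\Hom_K(J,A)\otimes\overline{\Q}$, both factoring through the $\sigma$-component, whose composite $\iota'\iota$ is the projector onto that component. By Shapiro's lemma,
\[
\Cor_{K/\Q}\circ\,\iota:\rH^1(K,V)_\sigma\longrightarrow\rH^1(\Q,V_f)
\]
is an isomorphism, and its inverse is restriction followed by $\iota'$. Both maps respect Kummer images of global points. So by \eqref{eq:KL} they identify $A(K)_\sigma$ with $\C\cdot Y_f$. By the projection formula for $h$, the point $Q=\iota^\vee Y_f$ is non-zero, and hence spans $A^\vee(K)_\sigma$.

Put $x=\Cor_{K/\Q}\iota(z_\gamma)$. By Theorem~\ref{thm:ERL} and the vanishing of $L(f,1)$, the class $x$ is orthogonal to $J(\Q_p)$. So it lies in the Selmer group, and $x=c\,Y_f$ for some $c\in\C_p$ by \eqref{eq:KL}. In particular $z_{\gamma,\sigma}\in A(K)_\sigma$, and $h(z_{\gamma,\sigma},Q)=c\,h(Y_f,Y_f)$. It remains to compute $c$.

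Take $\fa=(q_0)$ for a prime $q_0\geq5$ outside $S$, and choose $\Sigma$ to contain $q_0$. Let $(\ell_k)$ be as in Proposition~\ref{prop:nonvanishing}, and put
\[
x_k=\Cor_{KF_k/F_k}\iota(z_{\gamma,F_k}).
\]
By \S\ref{subsec:units}, these classes have bounded denominators, with coefficients in a fixed finite extension of $\Q_p$. By \eqref{eq:norm},
\[
\Cor_{F_k/\Q}x_k=\ell^{-1}(\ell+1-a_\ell)\,c\,Y_f .
\]
Let $\mathcal{P}_S=L_S'(f,1)/L'(f,1)$ be the product of the inverse Euler factors at $S$. The primes in $S$ split completely in $F_k$, so Theorem~\ref{thm:ERL} gives
\[
\sum_g\langle\loc(gx_k),Y_f\rangle_p\;g=\mathcal{P}_S\,\per_\gamma(\log Q)\,\Xi_k .
\]
Multiply the $x_k$ by a fixed integer, and extend Proposition~\ref{prop:rubin} by linearity. We obtain
\[
(2-a)\,c\,h_k(Y_f,Y_f)\approx e\,\mathcal{P}_S\,\per_\gamma(\log Q)\,\dot\Xi_k .
\]
Multiplying by $h(Y_f,Y_f)$ and applying Theorem~\ref{thm:GZ} gives
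\[
(2-a)\,h_k(Y_f,Y_f)\cdot\Bigl(c\,h(Y_f,Y_f)-L_S'(f,1)\per_\gamma(\log Q)\Bigr)\approx0 .
\]
The last factor does not depend on $k$, and $(2-a)h_k(Y_f,Y_f)\not\approx0$. So the last factor is zero.
\end{proof}

\section{The equivariant Tamagawa number conjecture}

\subsection{Proof of Theorem~\ref{thmC}}

We need a non-vanishing statement for logarithms. It is of the kind proved by Burungale--Skinner--Wan \cite{BSW}, and we include the short argument.

\begin{lemma}\label{lem:log}
If $A^\vee(K)_\sigma\neq0$, then $\log$ is non-zero on $A^\vee(K)_\sigma$.
\end{lemma}

\begin{proof}
Passing to an isogeny factor, we may assume that $L$ is a field. Let $Q\in A^\vee(K)$ have infinite order. The line $\Lie(A^\vee)_\sigma$ is a summand of $\Lie(A^\vee)\otimes_K\C_p$ for one embedding $K\to\C_p$. The corresponding coordinate is an $L$-eigendifferential $\omega$, defined over $\overline{\Q}$.

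Suppose that $\omega(\log Q)=0$. The $p$-adic analytic subgroup theorem \cite{FP} then gives a non-zero abelian subvariety $Z\subset A^\vee_{\overline{\Q}}$ on which $\omega$ vanishes. So $\omega$ vanishes on $\sum_{x\in\fA}xZ$. This sum is all of $A^\vee$, since it is stable under $\fA$ and $[L:\Q]=2\dim A$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Fix $p$ and an isomorphism $\C\simeq\C_p$.

If $r_\sigma=0$, then $\langle z_{\gamma,\sigma},\cdot\rangle_p\neq0$ by Theorem~\ref{thm:ERL}. By Corollary~\ref{cor:basis}, $z_{\gamma,\sigma}$ spans $\rH^1(\cO_S,V)_\sigma$. So the Selmer group of $V_\sigma$ is zero.

If $r_\sigma=1$, then $z_{\gamma,\sigma}$ is a non-zero element of $A(K)_\sigma$, by Theorem~\ref{thm:PR} and Lemma~\ref{lem:log}. By Corollary~\ref{cor:basis}, $\rH^1(\cO_S,V)_\sigma=A(K)_\sigma$.

Thus $\dim A(K)_\sigma=r_\sigma$ for all $\sigma$, the group $\sha(A/K)[p^\infty]$ is finite, and $\rH^2(\cO_S,V)=0$. Comparing Theorems~\ref{thm:ERL} and~\ref{thm:PR} with \eqref{eq:eta}, we find that $\eta_\sigma=z_{\gamma,\sigma}$ for all $\sigma$. Corollary~\ref{cor:basis} now gives \eqref{eq:ETNC}.

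This holds for all $p$ and all isomorphisms $\C\simeq\C_p$. Restricting coefficients to $\Z$ shows that the analytic order of $\sha(A/K)$ is a rational number whose $p$-part is $\#\sha(A/K)[p^\infty]$ for every $p$. Hence $\sha(A/K)$ is finite, and $T\Omega=0$ by property (c).
\end{proof}

\subsection{Theorem~\ref{thmC} implies Theorem~\ref{thmA}}

Put $A=\Res_{F/K}E$ and $\fA=\End_K(A)$. Since $F(E_{\rm tors})/K$ is abelian, the conjugates $E^g$ for $g\in\Gal(F/K)$ are $F$-isogenous to $E$, and $\fA$ is an order in a product of CM fields \cite[Thm.~4.1]{GS}. The Hecke characters attached to $A$ are the $\lambda$ with $\lambda\circ N_{F/K}=\psi_E$, together with their complex conjugates. So they all satisfy \eqref{H}.

Writing $H_E$ for the first homology of $E(\C)$, we have
\[
\fA=\Hom_F(E,A_F)=\bigoplus_g\Hom_{\cO_K}(H_E,H_{E^g})=\Hom_{\cO_K}(H_E,H_A).
\]
Hence $H_A\simeq\fA\otimes_{\cO_K}H_E$ is invertible over $\fA$, and Theorem~\ref{thmC} applies. The last assertion of Theorem~\ref{thmA} follows from property (a), by restricting coefficients to $\Z$. \qed

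\subsection{Proof of Theorem~\ref{thmB}}\label{subsec:descent}

By property (a), we may assume that $K\subset F$ and that $\End_K(E)=\cO_K$. Write
\[
\widetilde G=\Gal(F/\Q)=G\rtimes\langle c\rangle,
\]
where $G=\Gal(F/K)$ and $c$ is complex conjugation. On $R=\cO_K[G]$, let $x\mapsto x^c$ be the $\cO_K$-linear map given by conjugation by $c$. Let $x\mapsto\bar x$ be complex conjugation of the coefficients. An irreducible representation $\varrho$ of $\widetilde G$ over $\C_p$ either extends a character $\chi=\chi^c$ of $G$, or is induced from a character $\chi\neq\chi^c$. We extend $\varrho$ to $R_p=R\otimes\Z_p$ using $K\subset\C_p$.

\begin{lemma}\label{lem:descent}
Let $x\in R_p^\times$ satisfy $x^c=\bar x$. Then there is $y\in\Z_p[\widetilde G]^\times$ with $\det\varrho(y)=\det\varrho(x)$ for every irreducible $\varrho$.
\end{lemma}

\begin{proof}
Write $\cO_K=\Z[\vartheta]$, put $n=\vartheta\bar\vartheta$, and write $x=u+v\vartheta$ with $u,v\in\Z_p[G]$. The hypothesis says that $v^c=-v$ and $u^c=u+(\vartheta+\bar\vartheta)v$. Hence
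\[
xx^c=x\bar x=uu^c+nv^2 .
\]
So $\det\varrho(x)=\chi(uu^c+nv^2)$ if $\varrho$ is induced from $\chi$. If $\varrho$ extends $\chi$, then $\chi(v)=0$ and $\det\varrho(x)=\chi(u)$.

Since $v^c=-v$, we can write $v=w-w^c$ with $w\in\Z_p[G]$, and then $v^2=wv+(wv)^c$. If $\varrho$ is induced from $\chi$, then $\varrho(1+c)$ has rank one. So for all $s\in\Z_p[G]$,
\begin{equation}\label{eq:rankone}
\det\varrho\bigl(1+s(1+c)\bigr)=\chi(1+s+s^c).
\end{equation}
The minimal $c$-invariant idempotents of $\Z_p[G]$ are central in $\Z_p[\widetilde G]$. So we may work in one of the corresponding factors of $\Z_p[G]$. There are two cases.

Suppose that the factor is local and that $c$ acts trivially on its residue field. Then $v=w-w^c$ lies in the maximal ideal, so $u$ is a unit. Take
\[
y=u\bigl(1+s(1+c)\bigr),\qquad s=\frac{n\,wv}{uu^c}.
\]
For induced $\varrho$, \eqref{eq:rankone} gives $\det\varrho(y)=\chi(uu^c+nv^2)$. For one-dimensional $\varrho$ we have $\chi(s)=0$, so $\varrho(y)=\chi(u)$.

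Otherwise, $c$ either exchanges two local factors or acts non-trivially on the residue field. Then the factor has no $c$-invariant character, and it contains an element $s_0$ with $s_0+s_0^c=1$. Take $y=1+(xx^c-1)s_0(1+c)$ and apply \eqref{eq:rankone}.

In both cases $y$ is a unit, because all its reduced norms are $p$-adic units.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The abelian variety $A=\Res_{F/\Q}E$ has an action of the crossed product $\fB=\cO_K\rtimes\widetilde G$. This order is free of rank two over each of its subrings $R$ and $\Z[\widetilde G]$. The first homology of $A$ is $\fB\otimes_{\cO_K}H_E$, which is projective. By Theorem~\ref{thmA} and property (a), $\mathrm{ETNC}(A,R)$ holds. In particular $\sha(A/\Q)$ is finite.

The element $c\in\fB$ acts on $R$ by $x\mapsto\bar x^c$. It exchanges the two embeddings of $K$, so it acts freely on the characters of $R$. Hence $\fB\otimes\C_p$ is a product of algebras of $2\times2$ matrices, with centre
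\[
Z=\{x\in R\otimes\C_p:x^c=\bar x\}.
\]
Using the fixed embedding of $K$, its simple modules are indexed by the characters $\chi$ of $G$. The module indexed by $\chi$ restricts to $R$ as the sum of the two characters in its orbit, and to $\widetilde G$ as ${\rm Ind}_G^{\widetilde G}\chi$.

It follows that the rank assertion for $R$ implies the one for $\fB$, and hence the one for $\Z[\widetilde G]$. It also follows that the two restriction maps on $K_1(\fB\otimes\C_p)=Z^\times$ are the inclusion $Z^\times\subset(R\otimes\C_p)^\times$ and, by Frobenius reciprocity, the map $x\mapsto(\det\varrho(x))_\varrho$.

By property (b), $T\Omega_p(A,\fB)$ is represented by some $x\in Z^\times$. Its restriction to $R$ vanishes, so $x\in R_p^\times$. Its restriction to $\Z[\widetilde G]$ is $T\Omega_p(A,\Z[\widetilde G])$, and is represented by $(\det\varrho(x))_\varrho$. By Lemma~\ref{lem:descent}, this is the reduced norm of a unit of $\Z_p[\widetilde G]$. So $T\Omega_p(A,\Z[\widetilde G])=0$ for every $p$ and every isomorphism $\C\simeq\C_p$. Property (c) completes the proof.
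\end{proof}

\end{document}
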